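\documentclass[letterpaper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Au}{\widetilde{\mathcal{A}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\e}{\epsilon}

\begin{document}

\title[Hyperbolic Aubry sets and Ma\~n\'e's conjecture]{Hyperbolic Aubry sets and Ma\~n\'e's conjecture in the smooth topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
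Ma\~n\'e conjectured that, after adding a generic potential to a Tonelli Lagrangian, the action is minimized by a single periodic orbit or equilibrium. For hyperbolic Aubry sets this was proved by Contreras in the $C^2$ topology. In this paper we prove the hyperbolic case in the $C^r$ topology, for every $r\le\infty$ and in every dimension. In particular, the conjecture holds whenever the critical energy level is Anosov. The manifold need not be compact. As a consequence, if a closed $1$-form on a pinched negatively curved manifold has a gap at infinity in the sense of Riquelme and Velozo, then after a $C^\infty$-small conformal change of the metric its unique maximizing measure is carried by a closed geodesic.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected manifold and $L:TM\to\R$ a Tonelli Lagrangian. Aubry--Mather theory studies the \emph{critical value}
$$c(L):=\sup_\gamma\ -\frac1T\int_0^T L(\gamma,\dot\gamma)\,dt,$$
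where $\gamma:[0,T]\to M$ ranges over all closed curves, together with the orbits that realize it. These orbits are organized by the \emph{Aubry set} $\Au(L)\subseteq TM$, which carries all the action-minimizing measures. For an introduction to the subject see \cite{mather,fathi}.

The dynamics on an Aubry set can be as complicated as that of any flow. When $M$ is closed, Ma\~n\'e \cite{mane} proved that $L+V$ has a unique minimizing measure for a generic potential $V\in C^\infty(M)$, and asked whether this measure is generically periodic. In the form that is now usual \cite{fr}, \emph{Ma\~n\'e's conjecture} in the $C^r$ topology states that $\Au(L+V)$ is a single periodic orbit or equilibrium for generic $V\in C^r(M)$.

Progress has been made in low regularity. Figalli and Rifford \cite{fr} closed Aubry sets by $C^1$-small potentials, and by $C^2$-small ones when there is a sufficiently regular critical subsolution. Contreras, Figalli and Rifford \cite{cfr} showed that on surfaces the Aubry set is $C^2$-generically hyperbolic. Contreras \cite{c24}, building on his work on expanding maps \cite{c16} and on \cite{hlmxz}, proved that hyperbolic Ma\~n\'e sets are $C^2$-generically periodic, and so obtained the $C^2$ conjecture on surfaces. These arguments close an orbit and then favor it by a bump function. They stop at $r=2$ because a jump of size $\delta$ costs an action of order $\delta^2$, while a $C^r$-small bump of width $\delta$ has height at most $\delta^r$. The closest result that we know of in higher regularity is due to Gao, Shen and Zhang \cite{gsz}, who solved the analogous problem for analytic and for generic expanding maps of the circle.

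In this work we settle the hyperbolic case in every regularity. The definitions, including the uniformity required of $L$ when $M$ is not compact, are given in Section \ref{prelim}.

\begin{theorem}\label{main:a}
Let $L$ be a $C^\infty$ Tonelli Lagrangian such that $\Au(L)$ contains a non-empty compact hyperbolic set. For every $r\in\N$ and $\e>0$ there exists $V\in C^\infty(M)$, constant outside a compact set and with $\|V\|_{C^r}<\e$, such that $\Au(L+V+V')$ is a single hyperbolic periodic orbit whenever $\|V'\|_{C^2}$ is small enough.
\end{theorem}

\begin{corollary}\label{main:b}
Let $M$ be closed, $L$ a $C^\infty$ Tonelli Lagrangian and $2\le r\le\infty$. Let $\mathcal H\subseteq C^r(M)$ be the open set of potentials $V$ for which the flow of $L+V$ on the energy level $c(L+V)$ is Anosov. Then $\Au(L+V)$ is a single periodic orbit for all $V$ in an open and dense subset of $\mathcal H$.
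\end{corollary}

We make no claim about Aubry sets that contain no hyperbolic set.

The basic examples come from negative curvature. Let $(M,g)$ be complete and non-elementary, with pinched negative sectional curvatures whose derivatives are bounded. Let $\lambda$ be a smooth closed $1$-form such that $\lambda$ and $\nabla\lambda$ are bounded, and regard it as a function on $T^1M$. We write $\beta(\lambda)$ for the supremum of $\int\lambda\,d\mu$ over the invariant probability measures of the geodesic flow, and call a measure \emph{maximizing} if it attains this value. The following quantity was introduced by Riquelme and Velozo \cite{rv}.

\begin{definition}
The number $\beta_\infty(\lambda)$ is the supremum of $\limsup_n\int\lambda\,d\mu_n$ over all sequences of invariant probability measures tending vaguely to zero. If the non-wandering set is compact we set $\beta_\infty(\lambda)=0$.
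\end{definition}

They proved that a maximizing measure exists when $\beta_\infty(\lambda)<\beta(\lambda)$. We show that under the same condition it is typically periodic.

\begin{theorem}\label{main:c}
Suppose that $\beta_\infty(\lambda)<\beta(\lambda)$. For every $r\in\N$ and $\e>0$ there exists $h_0\in C^\infty(M)$ with $\|h_0\|_{C^r}<\e$ and the following property. For every smooth $h$ which is $C^2$-close to $h_0$, the form $\lambda$ has a unique maximizing measure for the geodesic flow of $e^{2h}g$, and this measure is carried by a closed geodesic.
\end{theorem}

On a closed manifold the hypothesis only says that $\lambda$ is not exact.

Our starting point is the argument of \cite{rv}: cut an orbit into its excursions away from a compact set, close each excursion at a controlled cost, and conclude that optimal orbits cannot spend their time where there is a gap. We apply it twice, first at the true infinity of $M$ and then with the complement of a neighborhood of a minimal set in the role of infinity. This confines all nearby Aubry sets to one horseshoe.

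We then add a random potential, and do not try to close any orbit. Convexity of the critical value forces the word frequencies of a minimizing subshift to be rigid. We prove that an infinite rigid subshift contains, at infinitely many scales, a cycle of pasts and futures along which an alternating sum of actions must almost vanish. For the length of geodesics and a cycle with two pasts, this sum is a cross ratio \cite{otal}. Its second variation with respect to the potential is a Green function, and is too large for such coincidences to occur with positive probability.

Random perturbations were used in ergodic optimization in \cite{bz,dlz}; see also \cite{hkl}. Playing a transversality estimate against the small entropy of the optimal set is the strategy of \cite{gsz}, which in turn adapts an argument of Tsujii \cite{tsujii}.

\medskip
\noindent{\bf Structure of the paper:} Section \ref{prelim} contains the background on Lagrangians, hyperbolic sets and subshifts. The two excursion arguments are in Section \ref{sec:exc}. Section \ref{sec:rigid} is combinatorial and deals with rigid subshifts. In Section \ref{sec:random} we study random potentials and prove the results stated above.

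\section{Preliminaries}\label{prelim}

\subsection{Aubry--Mather theory}
Fix a complete Riemannian metric on $M$ and let $\pi:TM\to M$ be the projection. A $C^2$ function $L:TM\to\R$ is \emph{Tonelli} if its fiberwise Hessian is positive definite and, for every $R>0$, it is bounded on $\{|v|\le R\}$ and $L(v)-R|v|$ is bounded below. The map $V\mapsto c(L+V)$ is convex, and it is $1$-Lipschitz for the uniform norm.

A function $u:M\to\R$ is \emph{dominated} if every absolutely continuous curve $\gamma:[a,b]\to M$ has non-negative \emph{reduced action}
$$\bar A(\gamma)=\int_a^b\big(L(\gamma,\dot\gamma)+c(L)\big)dt-u(\gamma(b))+u(\gamma(a)).$$
Dominated functions exist and are Lipschitz. A curve is \emph{calibrated} by $u$ if all its segments have zero reduced action. The set $\Au(L)$ consists of the vectors whose Euler--Lagrange orbit is calibrated by every dominated function. We use the following facts (see \cite{mather,fathi}, and \cite{c01,fm} for non-compact $M$).
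\begin{enumerate}
\item[(A1)] $\Au(L)$ is closed, invariant and contained in the energy level $c(L)$. Through each point of $\pi\Au(L)$ pass closed curves of duration at least $1$ and arbitrarily small reduced action.
\item[(A2)] A calibrated curve defined on $\R$ is an orbit, and its $\omega$-limit set lies in $\Au(L)$.
\item[(A3)] On the set of vectors whose whole orbit is calibrated by a given $u$, the map $\pi$ is injective and has a locally Lipschitz inverse.
\end{enumerate}
A zero vector in $\Au(L)$ lies over a minimum of $x\mapsto L(x,0)$, so it is an equilibrium. Integrating the inequality $\bar A\ge0$ gives
\begin{equation}\label{eq:closed}
c(L)\ge-\int L\,d\hat\nu
\end{equation}
for every compactly supported probability measure $\hat\nu$ which is invariant under the flow of some Tonelli Lagrangian, not necessarily $L$.

\subsection{Hyperbolic sets}
By a \emph{hyperbolic set} we mean a compact invariant set without equilibria, contained in one energy level, which is uniformly hyperbolic for the flow $\varphi_t$ on that level. Orbits in $\Au(L)$ have no conjugate points. Over a hyperbolic subset of $\Au(L)$ the weak stable and weak unstable bundles are therefore the Green bundles, and they contain no non-zero vertical vector \cite{ci}.

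The next lemma is due to Bowen \cite{bowen} for subsets of basic sets. We include a proof, which follows Ma\~n\'e \cite{mane79}.

\begin{lemma}\label{lem:dim}
A minimal hyperbolic set $K_0$ meets every local transversal in a totally disconnected set.
\end{lemma}
\begin{proof}
Suppose that some such intersection contains a non-trivial continuum. Then $K_0$ contains no periodic orbit. Choose non-trivial subcontinua $C_j$ through a point $v$, with diameters tending to zero, and push them along the orbit of $v$ by the holonomies between normal discs. Fix a small $\delta_0>0$. If the images of some $C_j$ stay $\delta_0$-close to that orbit forever, then $C_j$ lies in a local weak stable leaf. Otherwise we stop at the first time $t_j$ at which distance $\delta_0$ is reached. Then $t_j\to\infty$, and a Hausdorff limit of the images is a non-trivial transversal continuum in a local weak unstable leaf. Sliding along the flow, and reversing time if necessary, we find a continuum of $K_0$ in a strong unstable leaf. Let $\delta>0$ be its diameter, measured in the leaf.

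Let $T$ be such that $\varphi_T$ expands distances in these leaves by at least $4$. Two different points of the orbit of $v$ do not lie on the same leaf, since otherwise the $\alpha$-limit set of $v$ would contain a periodic orbit. By compactness, $v$ has an open neighborhood $B$ in $K_0$ such that two points of $B'=\varphi_{[-T,0]}B$ at leaf distance at most $\delta$ are at leaf distance at most $\delta/4$. An unstable continuum $C\subseteq K_0$ of diameter $\delta$ thus has a point at distance at least $3\delta/8$ from $C\cap B'$. Hence it has a subcontinuum of diameter at least $\delta/4$ which misses $B'$, and the image of this subcontinuum under $\varphi_T$ again contains a continuum of diameter $\delta$. Iterating, we obtain a point of $K_0$ whose forward orbit misses $B$. This contradicts minimality.
\end{proof}

\subsection{Subshifts}
Let $K$ be a two-sided minimal subshift over a finite alphabet, with shift map $\sigma$. We write $\cL_n$ for the set of its words of length $n$, and $[w]$ for the cylinder of $w$ starting at $0$. If $K$ is infinite, then $\#\cL_{n+1}>\#\cL_n>n$. A word of $K$ is \emph{right special} if it has two different right extensions by one letter, \emph{left special} if it has two left extensions, and \emph{bispecial} if it is both (see \cite{cassaigne}).

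Let $K_n$ be the set of sequences all of whose words of length $n$ are in $\cL_n$. These are the paths in the \emph{Rauzy graph} $\mathcal G_n$, which has vertices $\cL_{n-1}$ and edges $\cL_n$ and is strongly connected. We have $h_{top}(K_n)\to h_{top}(K)$.

\begin{lemma}[Bressaud--Quas]\label{lem:bq}
The set $K_n$ contains a periodic orbit of period $e^{o(n)}$.
\end{lemma}
\begin{proof}
By \cite{bq}, a one-step subshift of finite type with $N$ symbols and entropy $h$ has a periodic orbit of period at most $1+Ne^{1-h}$. Take $\cL_n$ as set of symbols, and allow $w\to w'$ when $ww'\in\cL_{2n}$. Then $N=e^{nh_{top}(K)+o(n)}$ and $h\ge nh_{top}(K)$, and all the concatenations lie in $K_n$.
\end{proof}

Finally we recall a theorem of Furman \cite{furman}. If $(a_n)$ is a continuous subadditive sequence over a uniquely ergodic system, and $a$ is the almost sure limit of $a_n/n$, then $\max a_n\le an+o(n)$.

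\section{Excursions and localization of the Aubry set}\label{sec:exc}

In this section we adapt the proof of \cite[Proposition 3.3]{rv}. Given a compact set $K_0\subseteq TM$, a \emph{penalty} for $K_0$ is a smooth function $\Psi\ge0$ on $M$, constant outside a compact set, which vanishes exactly on $\pi K_0$ and to infinite order there. Penalties exist, and their positive multiples are penalties. If $K_0$ is invariant, then adding $\Psi$ to $L$ changes neither the flow on $K_0$ nor its linearization.

\begin{proposition}\label{prop:loc}
Let $K_0\subseteq\Au(L)$ be a compact minimal set, $\Psi$ a penalty for $K_0$ and $\mathcal N$ a neighborhood of $K_0$. If $\|V\|_{C^2}$ is small enough, then $\Au(L+\Psi+V)$ is non-empty and contained in $\mathcal N$.
\end{proposition}
\begin{proof}
We may assume that $c(L)=0$. Then $c(L+\Psi)=0$ by \eqref{eq:closed}. Fix a function $u$ dominated for $L$. For a continuous $W$ with $\|W\|_\infty\le\eta$, define the \emph{cost} of a curve to be $\bar A(\gamma)+\int(\Psi+W)dt$. The cost of a closed curve is its action for $L+\Psi+W$.

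Let $d$ be the distance to $\pi K_0$. Fix $R>0$ and put $U=\{d\le2R\}$ and $N=\{\Psi\le\eta\}$. There is $m>0$ with $\Psi\ge2m$ on $\{d\ge R\}$, and we take $\eta\le m$. Consider a curve in $\{\Psi\ge\eta\}$ which has a point outside $U$, and which either meets $N$ or has duration at least $1$. Given $\tau<1$, it either spends time $\tau$ in $\{d\ge R\}$, or covers a distance $R$ in time less than $\tau$. For small $\tau$ the second option has reduced action at least $1$, by superlinearity. So the curve costs at least $a:=\min\{1,m\tau\}$, and $a$ does not depend on $\eta$.

By minimality, every orbit segment of $K_0$ of some duration $T(\delta)$ has $\delta$-dense projection in $\pi K_0$. For $\delta\le R$, two points of $\{d\le\delta\}$ can therefore be joined inside $U$ by a piece of orbit of $K_0$ and three unit speed geodesics of length at most $\delta$. This connection costs at most
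\begin{equation}\label{eq:connect}
C\delta+\eta T(\delta).
\end{equation}
We choose $\delta$, and then $\eta$, so that \eqref{eq:connect} is at most $a/2$ and $N\subseteq\{d\le\delta\}$.

Let now $\gamma$ be a closed curve of duration at least $1$ with a point outside $U$. If it misses $N$, it costs at least $a$. Otherwise we replace by a connection each of its finitely many excursions from $N$ that leave $U$. This gives a closed curve in $U$ and lowers the cost by at least $a/2$.

Put $L'=L+\Psi+V$ and $c'=c(L')$, where $\|V\|_\infty\le\eta/3$. For $W=V+c'$ all closed curves have non-negative cost, so those considered in the last paragraph cost at least $a/2$. By (A1) we get $\pi\Au(L')\subseteq U$. For $W=V+c'-1/j$, with $j$ large, some closed curve has negative cost, and we can take it in $U$. Its iterates contain a segment of duration $\sqrt j$ whose reduced action for $L'$ is at most $2/\sqrt j$. By Tonelli's compactness theorem these segments accumulate on a calibrated curve $\R\to U$. Hence $\Au(L')\ne\emptyset$ by (A2).

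It remains to control the velocities. Let $V_j\to0$ in $C^2$ and $v_j\in\Au(L+\Psi+V_j)$. By (A1) the sequence $(v_j)$ is bounded; let $v$ be a limit point. Since $R$ was arbitrary, the orbit of $v$ for $L+\Psi$ projects into $\pi K_0$. As a limit of calibrated orbits, it minimizes the action of $L+\Psi$ between any two of its points, with free duration. By \eqref{eq:connect} with $W=0$, it is calibrated by $u$. Then (A3) gives $v\in K_0$.
\end{proof}

We now turn to the setting of Theorem \ref{main:c}. Let $L=\frac12|v|^2-\lambda(v)$. For a bounded smooth function $h$, let $\beta_h$ be the supremum of $\int_\gamma\lambda/\mathrm{length}_h(\gamma)$ over closed curves, where length is measured with $e^{2h}g$. It is continuous in $h$ for the uniform norm. A free homotopy class either has a closed $g$-geodesic as its shortest element or contains arbitrarily short curves, and periodic measures are dense \cite[Section 2.2]{rv}. Hence $\beta_0=\beta(\lambda)$. This number is positive, because reversing geodesics shows that $\beta_\infty(\lambda)\ge0$.

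For $t>0$ we have $\frac12|v|^2+\frac12t^2e^{2h}\ge te^h|v|$, with equality when $|v|=te^h$. It follows that $L+\frac12t^2e^{2h}$ has critical value zero exactly when $t=\beta_h$. We put
$$L_h=L+\tfrac12\beta_h^2e^{2h}.$$
A function $u$ dominated for $L_h$ satisfies
\begin{equation}\label{eq:defect}
\beta_h\,\mathrm{length}_h(\gamma)-\int_\gamma\lambda-u(\gamma(b))+u(\gamma(a))\ge0,
\end{equation}
with equality exactly for the reparametrizations of calibrated curves. Let $\mu$ be an invariant probability measure of the geodesic flow $(g_t)$ of $e^{2h}g$. The function $u\pi g_1-u\pi$ is bounded, and by recurrence and the ergodic theorem its integral is zero. So $\int\lambda\,d\mu\le\beta_h$, with equality only if all the geodesics in the support of $\mu$ are calibrated after reparametrization.

\begin{proposition}\label{prop:gap}
If $\beta_\infty(\lambda)<\beta(\lambda)$, then $\Au(L)$ contains a non-empty compact hyperbolic set.
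\end{proposition}
\begin{proof}
By \cite[Corollary 3.7]{rv}, a bounded uniformly continuous potential with $\beta_\infty<\beta$ has a maximizing measure. (If the non-wandering set is compact this is automatic.) Let $\mu$ be an ergodic one. After scaling the velocities, its support is calibrated and has a dense set of recurrent points, so by (A2) it lies in $\Au(L)$. Compact invariant sets are hyperbolic, so it is enough to show that the support is compact.

Suppose it is not. Let $Q$ be the part of the non-wandering set over a closed ball of large radius $R$. A $\mu$-typical orbit makes excursions from $Q$ of arbitrarily long duration $T$. By the equality in \eqref{eq:defect}, the integral of $\lambda$ along such an excursion is at least $\beta(\lambda)T-C(Q)$. Given $\e\in(0,1)$, the excursion is $\e$-shadowed by a periodic orbit of period at most $T+C(Q,\e)$; this is the closing property recalled in \cite[Section 3]{rv}. The corresponding periodic measure gives mass $O(1/T)$ to the vectors over the concentric ball of radius $R-1$. Letting $T\to\infty$, and then $\e\to0$ and $R\to\infty$, we obtain measures which tend vaguely to zero and whose averages tend to $\beta(\lambda)$. This contradicts the gap.
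\end{proof}

\section{Subshifts with rigid frequencies}\label{sec:rigid}

\begin{definition}\label{def:rigid}
A minimal subshift $K$ with an invariant probability measure $\mu$ is \emph{rigid} if there are $\theta<1$ and an integer $\rho\ge2$ such that, for all large $n$, every invariant probability measure $\nu$ on $K_{\rho n}$ satisfies
$$|\nu[w]-\mu[w]|\le\theta^n\quad\text{whenever }|w|\le n.$$
\end{definition}

Throughout this section $K$ is rigid and infinite.

\begin{lemma}\label{lem:exact}
The subshift $K$ is uniquely ergodic and has zero entropy. For large $n$, every periodic orbit of $K_{\rho n}$ contains each word $w$ with $|w|\le n$ with frequency exactly $\mu[w]$.
\end{lemma}
\begin{proof}
Unique ergodicity is immediate. Compare $\mu$ with a periodic orbit of $K_{\rho n}$ given by Lemma \ref{lem:bq}. We see that $e^{o(n)}$ words of length $n$ have total measure at least $1-e^{o(n)}\theta^n$. So the entropy is zero, and $\#\cL_n=e^{o(n)}$.

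The frequencies of $w$ in two simple cycles of $\mathcal G_{\rho n}$ are thus rational numbers with denominators $e^{o(n)}$, and they differ by at most $2\theta^n$. For large $n$ they are equal. Every closed path decomposes into simple cycles, so all the periodic orbits of $K_{\rho n}$ give $w$ the same frequency. Among them are those of $K_{\rho n'}$, for every $n'\ge n$. Hence this frequency is $\mu[w]$.
\end{proof}

Let $Q_n$ be the least common denominator of the numbers $\mu[w]$, $|w|\le n$. Then $Q_n\ge\#\cL_n>n$, and for large $n$ the length of every closed path in $\mathcal G_{\rho n}$ is a multiple of $Q_n$. In particular, for every long word $w$,
\begin{equation}\label{eq:return}
\text{occurrences of $w$ in $K$ are more than $|w|/\rho$ apart, and }\ \mu[w]\le\rho/|w|.
\end{equation}

\begin{lemma}\label{lem:linear}
We have $Q_n\le2\rho^3n+1$ for infinitely many $n$.
\end{lemma}
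\begin{proof}
Let $n$ be large, $N=\rho^2n$ and $t=Q_n-1$. We claim that a word of $K_N$ of length $N+t$ is determined by its first $N$ and its last $N$ letters. Two words which share these letters can be completed by one and the same path to closed paths of $\mathcal G_N$ of equal length. By Lemma \ref{lem:exact}, their subwords of length $\rho n$ at the positions $0,\dots,t-1$ form the same multiset. These subwords are the edges of two paths in $\mathcal G_{\rho n}$ with the same initial vertex. Since $t<Q_n$, neither path repeats a vertex. So the paths coincide, and the claim follows.

Let $E_m=-\sum_{w\in\cL_m}\mu[w]\log\mu[w]$ and $e_m=E_m-E_{m-1}$. The sequence $(e_m)$ is non-increasing, and $E_m\le\log Q_m$. Consider the stationary Markov chain on $\mathcal G_N$ whose edge distribution is given by $\mu$. Its words of length $N+t$ have entropy $E_N+te_N$. The lengths of closed paths in $\mathcal G_N$ are multiples of $Q_{\rho n}$, so each edge has a phase in $\Z/Q_{\rho n}\Z$ which increases by one at every step. The phase is uniformly distributed, and the first edge of a word determines the phase of the last one. The claim now gives
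$$E_N+te_N\le2E_N-\log Q_{\rho n},\qquad\text{hence}\qquad te_N\le E_N-E_{\rho n}\le Ne_{\rho n}.$$
Since $\mu$ has no atoms, $\sum e_m=\infty$. Therefore all the $e_m$ are positive, and $e_{\rho^2n}\ge e_{\rho n}/(2\rho)$ for infinitely many powers $n$ of $\rho$. For these $n$ we get $t\le2\rho^3n$.
\end{proof}

\begin{proposition}\label{prop:cycle}
There are $C_0\in\N$ and $\delta>0$ such that, for infinitely many $n$, we can find integers $2\le k\le C_0$ and $\delta n\le\ell\le n$, a word $w$ of length $n+1$, and words $y_a,z_a$ $(a\in\Z/k\Z)$ of length $\ell$, with the following properties.
\begin{enumerate}
\item[(i)] The words $y_awz_a$ and $y_awz_{a+1}$ occur in $K$.
\item[(ii)] The $y_a$ differ pairwise in their last $o(n)$ letters, and the $z_a$ differ pairwise in their first $o(n)$ letters.
\item[(iii)] $\mu[w]\ge1/(C_0n)$.
\item[(iv)] There is a periodic orbit $O\subseteq K_n$, of period at most $C_0n$, whose set of words of length $\ell$ is $\cL_\ell$.
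\end{enumerate}
\end{proposition}
\begin{proof}
Let $N\to\infty$ along the sequence given by Lemma \ref{lem:linear}, and put $Q=Q_N=O(N)$. We pass to subsequences freely.

\emph{Step 1: there are boundedly many bispecial words with length in $[N/(8\rho),N-1]$.} Let $\tau_m$ be the sum of $\mu[w]^2$ over the right special words of length $m$. There are at most $\#\cL_{m+1}-\#\cL_m$ such words, and $\#\cL_N\le Q$. So for some $m_0\in[N/(16\rho),N/(8\rho)]$ there are $O(1)$ of them, and $\tau_{m_0}=O(N^{-2})$ by \eqref{eq:return}. Removing the first letter of a right special word leaves a right special word. Moreover, if $w$ is left special and $|w|<N$, then $\mu[w]$ is split among its left extensions into at least two positive multiples of $1/Q$. Thus $Q^2(\tau_m-\tau_{m+1})$ is at least the number of bispecial words of length $m$. Summing over $m\ge m_0$ proves the assertion.

Let $\Lambda_N$ be the set of lengths of these words. We may assume that $\Lambda_N/N$ converges to a finite set $\Lambda$. Fix $t_1\in(1/4,1/2)\setminus\Lambda$ and put $n_1=\lfloor t_1N\rfloor$.

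\emph{Step 2: the word $w$.} The space of real circulations on $\mathcal G_{n_1}$ has dimension $\#\cL_{n_1}-\#\cL_{n_1-1}+1\ge2$. So it contains some $J\ne0$ of total mass zero. We define $J$ on shorter words by summing over extensions; left and right extensions give the same result. As the graph is strongly connected, $J$ is a linear combination of closed paths. By Lemma \ref{lem:exact}, it vanishes on the words of length at most $n_1/\rho$.

Let $m$ be the least length at which $J$ does not vanish, and choose a word of that length on which $J\neq0$. Let $w_0$ be this word without its first and last letters. Since $J$ vanishes at length $m-1$, the word $w_0$ is bispecial, and $m-2\in\Lambda_N$. We may assume that $m/N$ converges to a point of $\Lambda$, which is then smaller than $t_1$. There are $0<\delta'<1/(10\rho)$ and a positive integer $s=o(N)$ such that
\begin{equation}\label{eq:nobis}
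\Lambda_N\cap[m-1+s,\ m+2\delta'N]=\emptyset.
\end{equation}

Let $w_j$ be $w_0$ with $js$ letters removed at each end. The numbers $\mu[w_j]$ are non-decreasing multiples of $1/Q$, and by \eqref{eq:return} they are $O(1/N)$ as long as $|w_j|\ge m/2$. So $\mu[w_j]=\mu[w_{j+1}]$ for some $j=O(1)$. Put $w=w_{j+1}$ and $n=|w|-1$; note that $N=O(n)$. In $K$ the word $w$ is always preceded by the same $s$ letters, and always followed by the same $s$ letters.

\emph{Step 3: the cycle.} Let $t=m-1-|w|=o(N)$. The matrix $J(ywz)$, indexed by the words $y,z$ of length $t$, is defined because $|w|+2t\le n_1$. It is non-zero, and its row and column sums vanish. Its support, seen as a bipartite graph, has no vertex of degree one and so contains a simple cycle. This gives distinct words $y_a$ and distinct words $z_a$ of length $t$ which satisfy (i). Their number $k$ satisfies $2\le k\le Q\mu[w]=O(1)$.

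Let $w^-$ and $w^+$ be the longest words by which $y_aw$ is always preceded and always followed. Then $s\le|w^+|<t$, and $w^-y_aww^+$ is bispecial of length $|w^-|+m-1+|w^+|$. By \eqref{eq:nobis} we have $|w^-|\ge\ell:=\lfloor\delta'N\rfloor$. The same argument applies to $wz_a$. So the words $y_a$ and $z_a$ extend to length $\ell$ in such a way that (i) and (ii) hold.

Property (iii) follows from $\mu[w]\ge1/Q$. For (iv) take a simple cycle of $\mathcal G_N$. Its length is at most $Q$, and it contains every word of $\cL_\ell$ by Lemma \ref{lem:exact}.
\end{proof}

\section{Random potentials and periodic minimizers}\label{sec:random}

Let $L$ be smooth and let $K_0\subseteq\Au(L)$ be a minimal hyperbolic set which is not a periodic orbit. Until Section \ref{sec:proofs} we assume that a penalty for $K_0$ has already been added to $L$, and that $c(L)=0$. We fix $r\ge6$ and put $d=\dim M-1$.

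\subsection{The horseshoe}
By (A3) there is a chart $(q^0,q)\in\R\times\R^d$, centered at a point of $\pi K_0$, in which $\dot q^0>0$ on $K_0$. Distances near that point are measured in this chart. By Lemma \ref{lem:dim}, the origin has a small open neighborhood $D$ in $\{q^0=0\}$ whose boundary misses $\pi K_0$. For small $\tau_0$, the orbits near $K_0$ that meet the box $B=[0,\tau_0]\times\overline D$ cross it from bottom to top.

Let $\varrho\ge0$ be a smooth function of $q^0$, supported in $(0,\tau_0)$ and with integral one. Choose smooth functions $H_0,\dots,H_d$, supported in the interior of $B$, such that near $B\cap\pi K_0$
$$H_0=\varrho(q^0)\qquad\text{and}\qquad H_\iota=\varrho(q^0)\,q^\iota\quad(1\le\iota\le d).$$
We also put $H_{d+1}=1$.

Let $\cW$ be a small open ball around zero in the Banach space of the functions $W=V+\kappa$, where $V\in C^r(M)$ is supported in $B$ and $\kappa\in\R$. For $W\in\cW$, the vectors over $D$ which are near $K_0$ and have zero energy for $L+W$ are parametrized by $x=(q,p)\in T^*D\subseteq\R^{2d}$. Here $p$ is the restriction of the momentum to $TD$. Let $F_W$ be the first return map. Let $f_W(x)$ be the integral of $L+W$ along the orbit from $x$ to $F_W(x)$, and $I_H(x)$ the integral of a function $H$ along it. These are $C^4$ functions of $(x,W)$ for smooth $H$. We extend them to $x\in\R^{2d}$ with bounded derivatives, and write $I_\iota=I_{H_\iota}$.

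Let $\vartheta=p\,dq$ and $\Omega=d\vartheta$. Along a line $W+tH$, the first variation formula for the action reads
\begin{equation}\label{eq:var}
df=F^*\vartheta-\vartheta+I_H\,dt
\end{equation}
in the variables $(x,t)$. Write $\dot F_H=\partial_tF$. The exterior derivative of \eqref{eq:var} shows that $F_W$ is symplectic and that
\begin{equation}\label{eq:dual}
\Omega(DF\,v,\dot F_H)=-dI_H(v).
\end{equation}

The part $X_0$ of $K_0$ over $D$ is a minimal hyperbolic Cantor set of $F_0$. A fine partition into clopen sets identifies it with a subshift $K^0$. Let $\Sigma=K^0_R$ with $R$ large. If $\cW$ is small, the shadowing lemma gives embeddings $x^W:\Sigma\to\R^{2d}$ with $x^W\circ\sigma=F_W\circ x^W$. Their images are hyperbolic, and contain all the $F_W$-orbits which stay in a fixed neighborhood of $X_0$ (compare \cite{anosov}). The map $W\mapsto x^W\in C(\Sigma,\R^{2d})$ is $C^3$, and it is Lipschitz for the $C^2$ norm of $W$. There are $C>1$ and $\theta<1$ such that $|x^W(\omega)-x^W(\omega')|$ is at most $C\theta^n$ if $\omega$ and $\omega'$ agree on $[-n,n]$, and at least $C^{-n-1}$ if they do not. We denote by $\Gamma_W(\omega)$ the arc along which the orbit of $x^W(\omega)$ crosses $B$.

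Given $W$ and $\omega$, put $x_i=x^W(\sigma^i\omega)$ and $A_i=DF_W(x_i)$. For bounded $(r_i)$, the unique bounded solution of $v_{i+1}=A_iv_i+r_i$ is $v_i=\sum_jG(i,j)r_j$, where $G$ is the \emph{Green function}. For $i>j$ we have $G(i,j)=A_{i-1}\cdots A_{j+1}P^s$, where $P^s$ is the projection onto $E^s$ along $E^u$. For $i\le j$ there is a similar formula with the inverses on $E^u$.

Let $\phi_W=f_W\circ x^W$. The derivative of $x_i$ in a direction $H$ is $\dot x_i=\sum_jG(i,j)\dot F_H(x_j)$, and \eqref{eq:var} gives
\begin{equation}\label{eq:first}
\partial_H\phi_W(\sigma^i\omega)=I_H(x_i)+\vartheta(\dot x_{i+1})-\vartheta(\dot x_i).
\end{equation}

\begin{lemma}\label{lem:nondeg}
If $\tau_0$ is small, $R$ is large and $\cW$ is small, then there is $c>0$ such that for all $i>j$
$$\max_{0\le\iota,\iota'\le d}\big|dI_\iota(x_i)\,G(i,j)\,\dot F_{H_{\iota'}}(x_j)\big|\ge c\,\|G(i,j)\|.$$
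\end{lemma}
\begin{proof}
Take $W=0$. As $\tau_0\to0$ we have $I_0\to1/\dot q^0$ and $I_\iota\to q^\iota/\dot q^0$ in $C^1$ near $X_0$. The spaces $E^s$ and $E^u$ contain no vertical vector. So for small $\tau_0$ the map $(dI_0,\dots,dI_d)$ is injective on each of them. They are Lagrangian and dual to each other under $\Omega$. Hence, by \eqref{eq:dual}, injectivity on $E^u$ means that the vectors $P^s\dot F_{H_{\iota'}}$ span $E^s$. Both properties persist uniformly near $X_0$ and for small $W$. Since $G(i,j)=G(i,j)P^s$ takes values in $E^s$, the lemma follows.
\end{proof}

\subsection{Almost sure rigidity}
For each level $l\ge1$ let $(\chi_S)_{S\in\cS_l}$ be a partition of unity on $B$ by rescaled translates of a fixed bump function, with supports of diameter at most $2^{-l}$ and bounded overlap. Thus $\#\cS_l=O(2^{(d+1)l})$. Define
$$V_\xi=\sum_{l\ge1}\gamma_l\sum_{S\in\cS_l}\sum_{\iota=0}^d\xi_{S,\iota}\,\chi_SH_\iota,\qquad\gamma_l=\e_02^{-(r+1)l},$$
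where the $\xi_{S,\iota}$ are independent and uniformly distributed in $[-1,1]$. Then $\|V_\xi\|_{C^r}\le C\e_0$. Put $W_\xi=V_\xi+c(L+V_\xi)$. By Proposition \ref{prop:loc}, if $\e_0$ is small then $W_\xi\in\cW$, and $\Au(L+V_\xi)$ is coded through $x^{W_\xi}$ by a non-empty subshift $\Sigma_\xi\subseteq\Sigma$. Our aim is the following result.

\begin{theorem}\label{thm:random}
Almost surely, every minimal subset of $\Sigma_\xi$ is a periodic orbit.
\end{theorem}

Given $\xi$, fix a dominated function for $L+V_\xi$, and let $\psi(\omega)$ be the reduced action of the orbit from $x_0$ to $x_1$. Then $\psi\ge0$, it vanishes on $\Sigma_\xi$, and it differs from $\phi_{W_\xi}$ by a continuous coboundary. It is a Lipschitz function of $x_0$, so for $K\subseteq\Sigma_\xi$ and large $n$
\begin{equation}\label{eq:psi}
0\le\psi\le C\theta^{n/2}\quad\text{on }K_n.
\end{equation}

\begin{lemma}\label{lem:sep}
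Let $K\subseteq\Sigma_\xi$ be minimal. There is $C_1\in\N$ such that the following holds for all large $\rho$ and $n$. If $\omega,\omega'\in K_{\rho n}$ do not agree on $[-n,n]$, then $\Gamma_{W_\xi}(\omega)$ and $\Gamma_{W_\xi}(\omega')$ are at distance at least $20\cdot2^{-C_1n}$.
\end{lemma}
\begin{proof}
For $\omega,\omega'\in K$, property (A3) bounds $|x_0(\omega)-x_0(\omega')|$ by a constant times the distance between the arcs. So this distance is at least $C^{-n}$, for some $C$. Every point of $K_{\rho n}$ agrees with a point of $K$ on a centered window of length $\rho n$, and their arcs are $O(\theta^{\rho n/2})$ apart.
\end{proof}

\begin{proposition}\label{prop:rigid}
Almost surely, every minimal subset $K$ of $\Sigma_\xi$ is rigid.
\end{proposition}
\begin{proof}
Fix $S\in\cS_l$ and put $H=\gamma_l\chi_SH_0$. As a function of $\xi_{S,0}\in\R$, the critical value is convex and uniformly Lipschitz, so its second derivative is a measure of bounded mass. By the Hardy--Littlewood maximal inequality, outside an event of probability $O(2^{-(d+2)l})$ we have
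\begin{equation}\label{eq:second}
c(L+V_\xi+tH)+c(L+V_\xi-tH)-2c(L+V_\xi)\le2^{(d+2)l}t^2\quad\text{for all }t.
\end{equation}
By Borel--Cantelli, almost surely this holds for all large $l$ and all $S\in\cS_l$. Fix such a $\xi$.

Let $\mu$ and $\nu$ be invariant probability measures on $K$ and $K_{\rho n}$. Let $\hat\mu,\hat\nu$ be their normalized suspensions, and $T_\mu,T_\nu$ their mean return times. We have $\int(L+W_\xi)d\hat\mu=0$, and $\int(L+W_\xi)d\hat\nu\le\eta:=C\theta^{\rho n/2}$ by \eqref{eq:psi}. We bound the first two terms of \eqref{eq:second} from below by \eqref{eq:closed}, using $\hat\mu$ and $\hat\nu$ respectively, and take $t=\pm\sqrt\eta$. This gives
\begin{equation}\label{eq:stab}
\Big|\int\gamma_l\chi_SH_0\,d(\hat\nu-\hat\mu)\Big|\le2^{(d+2)l+1}\sqrt\eta.
\end{equation}

Let $Z$ be a cylinder on $[-n,n]$ and take $l=C_1n$. By Lemma \ref{lem:sep}, a sum of some of the $\chi_S$, $S\in\cS_l$, is equal to $1_Z(\omega)$ on $\Gamma_{W_\xi}(\omega)$ for every $\omega\in K_{\rho n}$. Summing \eqref{eq:stab} we get
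$$\Big|T_\nu^{-1}\int_ZI_0(x_0)\,d\nu-T_\mu^{-1}\int_ZI_0(x_0)\,d\mu\Big|\le C^n\theta^{\rho n/4},$$
where $C$ does not depend on $\rho$. The function $I_0(x_0)$ is bounded away from zero and varies by $O(\theta^n)$ on $Z$. So for large $\rho$
$$\sum_Z\big|T_\nu^{-1}\nu(Z)-T_\mu^{-1}\mu(Z)\big|=O(\theta^n).$$
In particular $T_\nu^{-1}-T_\mu^{-1}=O(\theta^n)$, and therefore $\sum_Z|\nu(Z)-\mu(Z)|=O(\theta^n)$.
\end{proof}

\subsection{Exchanging pasts and futures}
Let $Y\subseteq\Sigma$ be a subshift, $\cU\subseteq\cW$ and $\alpha>0$. We say that $(Y,\cU)$ has \emph{rate greater than $\alpha$} if $\|G(i,j)\|\le Ce^{-\alpha'|i-j|}$ on $Y\times\cU$, for some $C$ and some $\alpha'>\alpha$. We assume this in the present subsection, and all constants are uniform on $Y\times\cU$.

A \emph{rectangle} with \emph{cuts} $i_-\le i_+$ is a family $\omega^{ab}\in Y$, $a,b\in\{0,1\}$, such that $\omega_i^{ab}$ is independent of $a$ for $i\ge i_-$ and independent of $b$ for $i\le i_+$. Any two ordered integers in $[i_-,i_+]$ are again cuts. For an array $X_i^{ab}$ we write $\delta_-X$ and $\delta_+X$ for the differences in $a$ and in $b$, and $\Delta=\delta_-\delta_+$. Put
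$$\Theta_i^-=\min\{1,e^{-\alpha(i-i_-)}\},\qquad\Theta_i^+=\min\{1,e^{-\alpha(i_+-i)}\}.$$
The array is \emph{tame} if $X_i=O(1)$, $\delta_\pm X_i=O(\Theta_i^\pm)$ and $\Delta X_i=O(\Theta_i^-\Theta_i^+)$. In this case
\begin{equation}\label{eq:area}
\sum_i|\Delta X_i|\le C(i_+-i_-+1)\,e^{-\alpha(i_+-i_-)}.
\end{equation}

\begin{lemma}\label{lem:tame}
If $\omega,\omega'\in Y$ agree on $[i_-,i_+]$, which may be a half-line, then $|x_i-x_i'|\le C(\Theta_i^-+\Theta_i^+)$. Over a rectangle, the array $(x_i)$ is tame, $C^2$ functions of tame arrays are tame, and $\sum_jG(i,j)r_j$ is tame whenever $(r_i)$ is.
\end{lemma}
\begin{proof}
Let $\Theta$ be a positive sequence with $\Theta_{i\pm1}\le e^\alpha\Theta_i$. The sequences $\Theta^\pm$, their sum and their product are of this kind. We have $\sum_j\|G(i,j)\|\Theta_j\le C\Theta_i$. So there is $\eta>0$ such that, for bounded $(v_i)$,
\begin{equation}\label{eq:weight}
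|v_{i+1}-A_iv_i|\le\eta|v_i|+\Theta_i\ \text{ for all }i\quad\Longrightarrow\quad|v_i|\le C\Theta_i\ \text{ for all }i.
\end{equation}
Indeed, it suffices to estimate $\sup_i|v_i|/(\Theta_i+t)$ and to let $t\searrow0$.

For $v=x'-x$ we have $|v_{i+1}-A_iv_i|\le C|v_i|^2$. This is at most $\eta|v_i|$ when $i$ lies in $[i_-,i_+]$ and is further than a fixed constant from its ends, and it is $O(\Theta_i^-+\Theta_i^+)$ elsewhere. This proves the first assertion, and shows that $\delta_\pm x_i=O(\Theta_i^\pm)$.

Suppose that $X$ is bounded and $\delta_\pm X=O(\Theta^\pm)$. Then $\Delta X=O(\min\{\Theta^-,\Theta^+\})$. For $\Phi$ of class $C^2$, comparison of $X^{11}$ with $X^{10}+X^{01}-X^{00}$ gives
$$\Delta\Phi(X)-D\Phi(X^{00})\Delta X=O\big(\Theta^-\Theta^++(\Theta^-+\Theta^+)|\Delta X|\big)=O(\Theta^-\Theta^+).$$
So $\Phi(X)$ is tame if $X$ is. With $\Phi=F_W$ and $v=\Delta x$, this estimate and \eqref{eq:weight} show that $(x_i)$ is tame. Hence $(A_i)$ is tame too.

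Finally let $v=Gr$, which is bounded. Taking first differences in $v_{i+1}=A_iv_i+r_i$ and using \eqref{eq:weight}, we get $\delta_\pm v=O(\Theta^\pm)$. The identity
$$\Delta(Av)=A^{00}\Delta v+(\Delta A)v^{11}+(A^{10}-A^{00})(v^{11}-v^{10})+(A^{01}-A^{00})(v^{11}-v^{01})$$
and \eqref{eq:weight} then give $\Delta v=O(\Theta^-\Theta^+)$.
\end{proof}

Let $G$ and $G'$ be the Green functions of $(\omega,W)$ and $(\omega',W')$. They satisfy $G(i,j)-G'(i,j)=\sum_tG(i,t)(A_t-A_t')G'(t,j)$. If $\omega$ and $\omega'$ agree on $[0,n]$ and $0\le m\le n/2$, the first assertion of the lemma therefore yields
\begin{equation}\label{eq:green}
\|(G-G')(n-m,m)\|\le Cn\,e^{-\alpha(n-2m)}\big(e^{-\alpha m}+\|W-W'\|_{C^r}\big).
\end{equation}

\subsection{Balanced cycles are unlikely}
The constants attached to a minimal subset of $\Sigma_\xi$ depend on $\xi$, so we sort them into countably many classes. A \emph{type} consists of positive integers $C_0,C_1$, positive rationals $\alpha,\delta_1,\e,\e_1,\e_2$, a subshift of finite type $Y\subseteq\Sigma$, and a ball $\cU$ from a fixed countable base of $\cW$. We require that the doubled ball $2\cU$ lies in $\cW$, that $(Y,2\cU)$ has rate greater than $\alpha$, and that
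\begin{equation}\label{eq:type}
\begin{gathered}
\e_2\le\e_1\le\tfrac18,\qquad\e<\min\{\alpha\e_2,\e_1\},\\
4(r+d+2)C_1\e_1+\e\le\tfrac12\delta_1,\qquad5C_0h_{top}(Y)<\tfrac1{16}\delta_1.
\end{gathered}
\end{equation}
Fix a type. For large $n$ put $m_1=\lfloor\e_1n\rfloor$, $m_2=\lfloor\e_2n\rfloor$ and $l=2C_1m_1$.

Consider integers $2\le k\le C_0$ and $2m_1\le\ell\le n$, a periodic orbit $O$ of period at most $C_0n$, a word $w$ of length $n+1$, and words $y_a,z_a$ $(a\in\Z/k\Z)$ of length $\ell$. Let $Y_O$ be the set of sequences all of whose words of length $\ell$ occur in $O$. Suppose that $Y_O\subseteq Y$, and that the words $y_aw$ and $wz_a$ occur in $Y_O$. We extend each $y_aw$ to the left and each $wz_b$ to the right within $Y_O$, by some fixed rule. This gives sequences
$$\omega^{ab}=\cdots y_aw\,z_b\cdots\in Y_O,$$
in which $w$ occupies $[0,n]$. Let $Z_-$ be the cylinder on $[-m_1-m_2,0]$ containing $\sigma^{m_1}\omega^{11}$, and $Z_+$ the cylinder on $[0,m_1+m_2]$ containing $\sigma^{n-m_1}\omega^{11}$. We call these data a \emph{pattern of size $n$} if for all $a,b$ and all $|i|\le m_2$
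\begin{equation}\label{eq:isolate}
\begin{aligned}
\sigma^{m_1+i}\omega^{ab}\in Z_-&\iff i=0\text{ and }a=1,\\
\sigma^{n-m_1+i}\omega^{ab}\in Z_+&\iff i=0\text{ and }b=1.
\end{aligned}
\end{equation}
There are at most $\exp(5C_0h_{top}(Y)n+o(n))$ patterns of size $n$.

For a quantity $X^{ab}$ put
$$\langle X\rangle=\sum_a(X^{aa}-X^{a,a+1})=\sum_a(X^{aa}-X^{a,a+1}-X^{1a}+X^{1,a+1}).$$
This is a sum of $k$ second differences over rectangles with cuts $(0,n)$. Define
$$\cD(W)=\sum_{i\in\Z}\big\langle\phi_W(\sigma^i\omega^{ab})\big\rangle.$$
By Lemma \ref{lem:tame}, this series converges uniformly on $2\cU$, and so do its first two derivatives in fixed smooth directions. By \eqref{eq:first} and \eqref{eq:area},
\begin{equation}\label{eq:dD}
\partial_H\cD=\sum_i\langle I_H(x_i)\rangle,\qquad\text{and}\qquad|\partial_{H_{d+1}}\cD|\le Cne^{-\alpha n}.
\end{equation}

Let $\mu_O$ be the invariant probability measure on $O$. We say that a pattern is \emph{balanced at $\xi$} if there is $\kappa\in\R$ such that $W=V_\xi+\kappa$ satisfies the following conditions.
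\begin{enumerate}
\item[(B1)] $W\in\cU$ and $\int\phi_W\,d\mu_O=0$.
\item[(B2)] If $\omega,\omega'\in Y_O$ do not agree on $[-2m_1,2m_1]$, then $\Gamma_W(\omega)$ and $\Gamma_W(\omega')$ are at distance at least $10\cdot2^{-l}$.
\item[(B3)] Along $\omega^{11}$ we have $\|G(n-m_1,m_1)\|\ge e^{-\alpha(n-2m_1)-\e n}$.
\item[(B4)] $|\cD(W)|\le e^{-(\alpha+\delta_1)n}$.
\end{enumerate}
By \eqref{eq:first}, the derivative of $\int\phi_Wd\mu_O$ with respect to $\kappa$ is the mean return time, which is bounded away from zero. So (B1) determines $\kappa$. It serves as a smooth substitute for the critical value.

\begin{proposition}\label{prop:unlikely}
A pattern of size $n$ is balanced with probability at most $Ce^{-\delta_1n/16}$, where $C$ depends only on the type. Consequently, almost surely every type has only finitely many balanced patterns.
\end{proposition}
\begin{proof}
The second assertion follows from the first, the count of patterns, \eqref{eq:type} and Borel--Cantelli. To prove the first, we may assume that $n$ is large. Fix all the coordinates of $\xi$ except the $N_l=O(2^{(d+1)l})$ coordinates of level $l$. Let $E\subseteq[-1,1]^{N_l}$ be the set where the pattern is balanced. We may assume that $E$ contains a point $\xi^*$, with corresponding function $W^*$.

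\emph{Step 1: two directions.} For $\xi\in[-5,5]^{N_l}$, the difference $V_\xi-V_{\xi^*}$ is $O(2^{-l})$ in $C^r$ and $O(4^{-l})$ in $C^2$. So the equation in (B1) defines $\kappa$ on this whole cube, and $W-W^*$ obeys the same bounds. In particular $W\in2\cU$, and the arcs $\Gamma_W$ move by $O(4^{-l})$.

Let $\chi_\pm$ be the sum of those $\chi_S$, $S\in\cS_l$, whose support comes within $2\cdot2^{-l}$ of an arc $\Gamma_{W^*}(\omega)$ with $\omega\in Y_O\cap Z_\pm$. By (B2), throughout the cube,
\begin{equation}\label{eq:plateau}
\chi_\pm=1_{Z_\pm}(\omega)\ \text{ near }\Gamma_W(\omega)\text{ in }B,\qquad\text{for all }\omega\in Y_O.
\end{equation}
By (B3) and Lemma \ref{lem:nondeg} we can choose $\iota_\pm\in\{0,\dots,d\}$ so that the number
$$P=dI_{\iota_+}(x_{n-m_1})\,G(n-m_1,m_1)\,\dot F_{H_{\iota_-}}(x_{m_1}),$$
computed along $\omega^{11}$, satisfies
\begin{equation}\label{eq:main}
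|P|\ge c\,e^{-\alpha(n-2m_1)-\e n}
\end{equation}
at $W^*$. Since $2^{-l}=O(e^{-\e_1n})$ and $\e<\e_1$, estimate \eqref{eq:green} shows that \eqref{eq:main} holds on the whole cube, with a smaller $c$.

Put $\gamma=\gamma_l/N_l$. For $\xi\in[-3,3]^{N_l}$ and $(s,t)\in[-1,1]^2$ let
$$W(s,t)=V_\xi+\gamma s\,\chi_-H_{\iota_-}+\gamma t\,\chi_+H_{\iota_+}+\kappa(s,t).$$
This corresponds to translating $\xi$ by a vector which depends linearly on $(s,t)$, does not depend on $\xi$, and has entries at most $2/N_l$.

\emph{Step 2: the mixed derivative.} By \eqref{eq:plateau}, along each passage of an orbit of $Y_O$ the two perturbations are either $0$ or $\gamma H_{\iota_\pm}$. Differentiating (B1), we see that $\kappa_s$ and $\kappa_t$ are $O(\gamma)$, and that $\kappa_{st}=O(\gamma^2)$. Near the $i$-th passage of $\omega^{ab}$, the functions $\gamma^{-1}\partial_sW$ and $\gamma^{-1}\partial_tW$ coincide with
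$$\zeta_i^-=1_{Z_-}(\sigma^i\omega^{ab})H_{\iota_-}+\gamma^{-1}\kappa_s,\qquad\zeta_i^+=1_{Z_+}(\sigma^i\omega^{ab})H_{\iota_+}+\gamma^{-1}\kappa_t.$$
These are bounded arrays with values in the span of $H_0,\dots,H_{d+1}$. Differentiating \eqref{eq:dD} gives
$$\gamma^{-2}\partial_s\partial_t\cD=\cB(\zeta^+,\zeta^-)+O(ne^{-\alpha n}),$$
where $\cB$ is the bilinear expression
$$\cB(\zeta,\zeta')=\sum_i\Big\langle dI_{\zeta_i}(x_i)\sum_jG(i,j)\dot F_{\zeta_j'}(x_j)+(\partial_{\zeta_i'}I_{\zeta_i})(x_i)\Big\rangle.$$
If $\zeta$ and $\zeta'$ are tame for cuts $0\le i_-\le i_+\le n$, then Lemma \ref{lem:tame} and \eqref{eq:area} give $|\cB(\zeta,\zeta')|\le Cne^{-\alpha(i_+-i_-)}$.

Write $\zeta^\pm=\hat\zeta^\pm+\check\zeta^\pm$. Here $\hat\zeta^-_i$ is $H_{\iota_-}$ if $i=m_1$ and $a=1$, and zero otherwise. Similarly $\hat\zeta^+_i$ is $H_{\iota_+}$ if $i=n-m_1$ and $b=1$, and zero otherwise. All four arrays are tame for the cuts $(m_1,n-m_1)$. By \eqref{eq:isolate}, $\check\zeta^-_i$ is independent of $a$ for $i\ge m_1-m_2$, and $\check\zeta_i^+$ is independent of $b$ for $i\le n-m_1+m_2$. So the left cut can be moved to $m_1-m_2$ for every array except $\hat\zeta^-$, and the right cut can be moved to $n-m_1+m_2$ for every array except $\hat\zeta^+$. Only the sequence $\omega^{11}$ contributes to $\cB(\hat\zeta^+,\hat\zeta^-)$, which is therefore equal to $P$. We conclude that
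$$\gamma^{-2}\partial_s\partial_t\cD=P+O\big(ne^{-\alpha(n-2m_1+m_2)}\big).$$
By \eqref{eq:main} and $\e<\alpha\e_2$, the error is negligible. Since $\gamma\ge c2^{-(r+d+2)l}$, condition \eqref{eq:type} gives
$$|\partial_s\partial_t\cD|\ge c\,e^{-(\alpha+\delta_1/2)n}\quad\text{on }[-1,1]^2.$$

\emph{Step 3: the measure estimate.} We use an elementary sublevel set argument, as in \cite{ccw}. Let $E_\xi$ be the set of $(s,t)$ at which (B4) holds. If the four corners of a rectangle $[s,s']\times[t,t']$ lie in $E_\xi$, then Step 2 gives $|s-s'||t-t'|\le Ce^{-\delta_1n/2}$. The set of such $(s,s',t,t')$ thus has measure at most $Ce^{-\delta_1n/4}$. By two applications of the Cauchy--Schwarz inequality, it has measure at least $|E_\xi|^4/16$. Hence $|E_\xi|\le Ce^{-\delta_1n/16}$.

Now integrate over $\xi$ in the cube of half-side $1+2/N_l$. This cube contains all the translates of $E$ involved, and its volume is at most $e^22^{N_l}$. Fubini's theorem gives $4|E|\le Ce^22^{N_l}e^{-\delta_1n/16}$, as required.
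\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Fix $\xi$ satisfying the conclusions of Propositions \ref{prop:rigid} and \ref{prop:unlikely}, and suppose that $\Sigma_\xi$ contains an infinite minimal set $K$. Take $\rho$ and $C_1$ as in Definition \ref{def:rigid} and Lemma \ref{lem:sep}, and $C_0,\delta$ as in Proposition \ref{prop:cycle}. We will show that the cycles of that proposition are balanced patterns of a single type, which is a contradiction.

\emph{The type.} Let $a_t=\log\|A_{t-1}\cdots A_0|_{E^s}\|$, computed for $W_\xi$, and let $-\alpha_K<0$ be the $\mu$-almost sure limit of $a_t/t$. By Furman's theorem,
\begin{equation}\label{eq:upper}
\max_Ka_t\le-\alpha_Kt+o(t).
\end{equation}
By symplectic duality the same bound holds for the backward iterates on $E^u$. Choose rationals in the following order. Let $\delta_1<\frac12\min\{\alpha_K\delta,|\log\theta|\}$. Let $\e_1\le\min\{1/8,\delta/(2\rho)\}$ satisfy $5(r+d+2)C_1\e_1\le\delta_1/2$. Let $\e_2=\e_1/(2\rho)$ and $\e<\min\{\alpha_K\e_2/2,\e_1\}$. Finally let $\max\{\alpha_K/2,\alpha_K-\e\}<\alpha<\alpha_K$. A rate greater than $\alpha$ can be checked on a single iterate, so it persists on $Y=K_{R'}$ for large $R'$, and on $2\cU$ for a small ball $\cU\ni W_\xi$. Since $h_{top}(K_{R'})\to0$, we obtain a type.

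\emph{The patterns.} Take the data of Proposition \ref{prop:cycle}, with $n$ large. Then $Y_O=K_\ell\subseteq Y$. Suppose that $\sigma^{m_1+i}\omega^{ab}\in Z_-$ with $|i|\le m_2$. The prefix of $w$ of length $m_1+1$ then occurs in $y_aw$ at the positions $0$ and $i$, so $i=0$ by \eqref{eq:return}. Property (ii) now gives $a=1$. The same argument applies to $Z_+$, so \eqref{eq:isolate} holds.

\emph{Conditions (B1) and (B2).} By \eqref{eq:psi} we have $\int\phi_{W_\xi}d\mu_O=O(\theta^{n/2})$. So (B1) holds for a function $W$ which differs from $W_\xi$ by a constant of size $O(\theta^{n/2})$. This is exponentially smaller than $e^{-\delta_1n}$, and hence than $2^{-l}$ and $e^{-\e n}$. Since $\ell\ge2\rho m_1$, Lemma \ref{lem:sep} gives (B2).

\emph{Condition (B3).} We argue as in \cite{dl}. By \eqref{eq:return} the sets $K\cap\sigma^{-t}[w]$, $0\le t\le n/\rho$, are disjoint, so by (iii) the measure of their union is bounded below. The union therefore contains a point with $a_{2n}\ge-2\alpha_Kn-o(n)$. We apply subadditivity and \eqref{eq:upper} to the two pieces of its orbit on either side of the middle part of $w$. This gives a point of $K\cap[w]$ at which
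$$\|G(n-m_1,m_1)\|\ge e^{-\alpha_K(n-2m_1)-o(n)}\ge2e^{-\alpha(n-2m_1)-\e n}.$$
Estimate \eqref{eq:green} transfers this to $(\omega^{11},W)$ and gives (B3).

\emph{Condition (B4).} By (i), choose for each $a$ a point of $K$ which reads $y_awz_a$ on $[-\ell,n+\ell]$. Let $\cD'$ be defined like $\cD(W_\xi)$, but with the pasts and futures of these points as the extensions of $y_a$ and $z_a$. Changing one past or one future at a time alters the sum by the second differences over a rectangle whose cuts are $n+\ell$ apart. So \eqref{eq:area} gives $|\cD(W_\xi)-\cD'|\le Cne^{-\alpha(n+\ell)}$.

A continuous coboundary contributes nothing to $\cD'$, so we may compute it with $\psi$. The terms with a plus sign come from points of $K$ and vanish. Since $\psi\ge0$, we get $\cD'\le0$. Using the words $y_awz_{a+1}$ instead gives the opposite inequality, so
$$|\cD(W_\xi)|\le Cne^{-\alpha(n+\ell)}.$$
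By \eqref{eq:dD} we also have $|\cD(W)-\cD(W_\xi)|\le Cne^{-\alpha n}\theta^{n/2}$. The choice of $\delta_1$ now gives (B4) for large $n$.
\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{main:a}]
We may assume that $r\ge6$. Let $K_0$ be a minimal subset of the given hyperbolic set. If $K_0$ is a periodic orbit put $V_1=0$. Otherwise let $V_1$ be the sum of a small penalty for $K_0$ and a small potential $V_\xi$ given by Theorem \ref{thm:random}. In both cases $\|V_1\|_{C^r}<\e/3$, and $\Au(L+V_1)$ contains a hyperbolic periodic orbit $\mathcal O$.

Let $\Psi$ be a penalty for $\mathcal O$ with $\|\Psi\|_{C^r}<\e/3$. By Proposition \ref{prop:loc}, if $\|V'\|_{C^2}$ is small then $\Au(L+V_1+\Psi+V')$ is a non-empty invariant set which is close to $\mathcal O$ and lies in a single energy level. By hyperbolicity it is the continuation of $\mathcal O$. To finish, we take for $V$ a smooth function which is close enough to $V_1+\Psi$ in $C^r$ and equal to it outside a compact set.
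\end{proof}

\begin{proof}[Proof of Corollary \ref{main:b}]
Smooth potentials are dense in $\mathcal H$, and for each of them the Aubry set is a non-empty hyperbolic set. By Theorem \ref{main:a}, each of them lies in the $C^r$ closure of the interior of the set of potentials whose Aubry set is a periodic orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:c}]
By Proposition \ref{prop:gap}, Theorem \ref{main:a} applies to $L=\frac12|v|^2-\lambda(v)$. Let $V$ be the potential it provides. The number $c'=c(L+V)$ is close to $\frac12\beta(\lambda)^2>0$. Define $h_0$ by $e^{2h_0}=1+V/c'$; it is $C^r$-small when $V$ is. The Lagrangian $L+V+c'=L+c'e^{2h_0}$ has critical value zero, so it is equal to $L_{h_0}$.

If $h$ is $C^2$-close to $h_0$, then $L_h-L_{h_0}$ is a $C^2$-small potential, and $\Au(L_h)$ is a periodic orbit. By the equality case of \eqref{eq:defect}, its projection is a closed geodesic of $e^{2h}g$ on which $\lambda$ has average $\beta_h$. So it carries a maximizing measure. For any maximizing measure, almost every geodesic is recurrent and, after reparametrization, calibrated. By (A2) it lies in $\Au(L_h)$. This proves uniqueness.
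\end{proof}

\end{document}
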